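\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\def\bfc{{\mathbf c}}\def\bfx{{\mathbf x}}
\def\dbE{{\mathbb E}}\def\dbT{{\mathbb T}}\def\dbZ{{\mathbb Z}}\def\dbF{{\mathbb F}}
\def\calC{{\mathcal C}}\def\calE{{\mathcal E}}\def\calV{{\mathcal V}}
\def\grA{{\mathfrak A}}\def\grB{{\mathfrak B}}\def\grM{{\mathfrak M}}
\def\grm{{\mathfrak m}}\def\grN{{\mathfrak N}}\def\grn{{\mathfrak n}}\def\grX{{\mathfrak X}}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Odd cubic Weyl sums]{The eighth moment of odd cubic Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the eighth moment of the exponential sum of length $X$ with argument $\alpha x^3+\beta x$ is $O(X^{29/7+\eps})$, and that the $s$-th moment is $O(X^{s-4+\eps})$ for $s\ge 101/12$. For a smoothly weighted sum, we obtain the conjectured eighth moment $O(X^{4+\eps})$ after removing a set of $\alpha$ of measure $O(X^{-3/20+\eps})$.
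\end{abstract}
\maketitle

\section{Introduction}
Write $e(z)=e^{2\pi iz}$, and put
$$g(\alpha,\beta)=\sum_{1\le x\le X}e(\alpha x^3+\beta x),\qquad I_s(X)=\int_0^1\int_0^1|g(\alpha,\beta)|^s\d\alpha\d\beta .$$
It is conjectured that $I_s(X)\ll X^{s/2}+X^{s-4}$, the critical exponent being $s=8$. Hua \cite{Hua} proved the first two of the estimates
\begin{equation}\label{1.1}
I_6(X)\ll X^{3+\eps},\qquad I_{10}(X)\ll X^{6+\eps},\qquad I_8(X)\ll X^{9/2+\eps},
\end{equation}
and the third follows by Schwarz's inequality. Using the cubic case of Vinogradov's mean value theorem \cite{W16}, Wooley \cite[Theorem 1.1]{W15} obtained
\begin{equation}\label{1.2}
I_8(X)\ll X^{13/3+\eps}\quad\text{and}\quad I_9(X)\ll X^{5+\eps}.
\end{equation}
Later work has concerned sums with general coefficients. Hughes and Wooley \cite{HW} treat the tenth moment, Lai and Wu \cite{LW} the eighth, and Maldague \cite{Mal} has extended the ninth moment estimate in (\ref{1.2}) to bounded coefficients. We improve both estimates in (\ref{1.2}).

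\begin{theorem}\label{t1.1}
For each $\eps>0$, one has
$$I_8(X)\ll X^{29/7+\eps}\qquad\text{and}\qquad I_s(X)\ll X^{s-4+\eps}\quad (s\ge 101/12).$$
\end{theorem}

The second estimate is best possible apart from the factor $X^\eps$. The first reduces the excess over the conjectured exponent from $\frac13$ to $\frac17$. We do not prove the conjectured bound $I_8(X)\ll X^{4+\eps}$. For a smoothly weighted sum, however, we obtain it outside a small set of $\alpha$. Fix a smooth even function $\phi:\mathbb R\to[0,1]$ which is supported in $[-2,2]$ and equal to $1$ on $[-1,1]$.

\begin{theorem}\label{t1.2}
There is a set $\grB=\grB(X)\subseteq[0,1)$, of measure $O(X^{-3/20+\eps})$, for which
$$\int_0^1\int_{[0,1)\setminus\grB}\Bigl|\sum_{x\in\dbZ}\phi(x/X)e(\alpha x^3+\beta x)\Bigr|^8\d\alpha\d\beta\ll X^{4+\eps}.$$
\end{theorem}

The main new ingredient is Theorem \ref{t5.3}. After Poisson summation, the eighth moment near the fractions with denominator $q$ becomes a sum of complete exponential sums $\lambda_q(\bfc)$ that are multiplicative in $q$. We take $q=p_1p_2r$, with $p_1$ and $p_2$ of comparable size. Deligne's theorem saves a factor $r$. Cauchy's inequality and a second Poisson summation then turn the average over $p_1$ and $p_2$ into the original mean value, with $X/r$ in place of $X$. This supplies unconditionally, for factorable moduli, cancellation of the kind that Hooley \cite{Hoo} and Heath-Brown \cite{HB98} derive from hypotheses on $L$-functions, and Wang \cite{Wang} from a large sieve hypothesis. The recursion is in the spirit of Heath-Brown's quadratic large sieve \cite{HB95}. The freedom to choose the moduli comes from Jutila's circle method \cite{Jut}. Its price is an exceptional set of $\alpha$, and it is this set that keeps us from the conjecture.

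In \S2 we pass to a square function over residue classes, and in \S3 we treat large values by refining the shifting argument of \cite{W15}. The sums $\lambda_q(\bfc)$ are estimated in \S4, the recursion is proved in \S5, and the theorems are deduced in \S6.

Throughout, $X$ is large. Statements involving $\eps$ hold for every $\eps>0$, and implicit constants may depend on $\eps$, $s$ and $\phi$. We write $\dbT=\mathbb R/\dbZ$, and $\oint$ denotes integration over $\dbT^2$. The letters $p$, $r$ and $\varpi$ denote primes, $p\sim D$ means $D<p\le 2D$, and $\dbE$ denotes an arithmetic mean. We use two standard facts about a symmetric convex body of area $A$ and a plane lattice of determinant $\Delta$, with first minimum $\mu_1$ relative to the body. The body contains $O(1+\mu_1^{-1}+A/\Delta)$ lattice points, and $O(1+A/\Delta)$ of these are primitive.

\section{A square function}
In \S\S2 and 3, the weight $\psi$ is either $\phi$ or the characteristic function of $(0,1]$. Put
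$$f_{d,\xi}(\alpha,\beta)=\sum_{x\equiv\xi\ ({\rm mod}\ d)}\psi(x/X)e(\alpha x^3+\beta x),\qquad f=f_{1,0},$$
$$U_d=\sum_{\xi\ ({\rm mod}\ d)}|f_{d,\xi}|^2,\qquad S_d=U_d-\sum_x\psi(x/X)^2 .$$
Both $U_d$ and $S_d$ have period $1/d$ in each variable, and $0\le U_d-S_d\le 5X$. We normalise the fourth moment of $S_d$ by writing
$$\Theta_d(\alpha)=d^2X^{-4}\int_0^1S_d(\alpha,\beta)^4\d\beta,\qquad W_d(X)=\int_0^1\Theta_d(\alpha)\d\alpha .$$
Let $\calE(V;\grA)$ be the measure of the set of $(\alpha,\beta)\in\grA\times\dbT$ with $|f(\alpha,\beta)|>V$, and put $\calE(V)=\calE(V;\dbT)$. Our first two lemmas are versions for residue classes of arguments that Maldague \cite[Propositions 4.4 and 5.1]{Mal} gives for short intervals.

\begin{lemma}\label{l2.1}
Let $d$ be a product of at most two distinct primes exceeding $3$. Suppose that $V^2\ge 10dX$ and that $\grA+1/d=\grA$. Then
$$V^4\calE(V;\grA)\ll\iint_{\alpha\in\grA,\ S_d>V^2/(2d)}S_d^2\d\alpha\d\beta .$$
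\end{lemma}

\begin{proof}
When $p>3$, the congruences $\xi_1+\xi_2\equiv m$ and $\xi_1^3+\xi_2^3\equiv n$ modulo $p$ have at most two solutions, unless $m\equiv n\equiv0$. By orthogonality and Cauchy's inequality, all complex numbers $z_\xi$ therefore satisfy
$$\dbE_{k,l\ ({\rm mod}\ p)}\Bigl|\sum_{\xi\ ({\rm mod}\ p)}z_\xi e((k\xi^3+l\xi)/p)\Bigr|^4\le3\Bigl(\sum_\xi|z_\xi|^2\Bigr)^2.$$
When $p\nmid t$, Minkowski's inequality then gives $\dbE_{k,l}U_t(\alpha+k/p,\beta+l/p)^2\le3U_{tp}(\alpha,\beta)^2$. Hence the mean of $|f|^4$ over the translates by $(k/d,l/d)$ is at most $9U_d^2$. If $|f|>V$, then $U_d>V^2/d$. The set on which $\alpha\in\grA$ and $U_d>V^2/d$ is invariant under these translations, and on it one has $S_d\ge\frac12U_d$. The lemma follows by integrating over this set.
\end{proof}

\begin{lemma}\label{l2.2}
When $d\le X$, there is a set $\grN_d\subseteq\dbT$ with $\int_{\grN_d}\Theta_d(\alpha)\d\alpha\ll X^\eps$, such that
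$$\int_0^1S_d(\alpha,\beta)^2\d\beta\ll X^2/d\quad\text{and}\quad S_d(\alpha,\beta)\ll X^{3/2}/d\qquad(\alpha\notin\grN_d).$$
In particular, one has $\oint S_d^4\ll X^{5+\eps}d^{-3}$.
\end{lemma}

\begin{proof}
Put $\Xi(\alpha)=\int_0^1S_d^2\d\beta$. As a function of $\beta$, the sum $S_d$ has only the frequencies $dh$ with $0<|h|\le4X/d$, so that $S_d^2\ll(X/d)\Xi$. By Parseval's identity, $\Xi$ is a sum of $O(X^3/d)$ terms $e(3\alpha dh(x-y)(x+y+dh))$ with bounded coefficients. Its constant term $\Xi_0$ is $O(X^2/d)$, and by the divisor bound its other Fourier coefficients are $O(X^\eps)$. Thus $\int_0^1(\Xi-\Xi_0)^2\d\alpha\ll X^{3+\eps}/d$. On the set $\grN_d$ where $\Xi>2\Xi_0$ we have $\Theta_d\ll dX^{-3}(\Xi-\Xi_0)^2$, and all the assertions follow.
\end{proof}

The next lemma allows us to remove a prime factor from the modulus.

\begin{lemma}\label{l2.3}
Suppose that $1\le E\le X$ and $p>2E$. Then for every $\alpha$ one has
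$$\dbE_{\varpi\sim E}\,\Theta_{p\varpi}(\alpha)\ll X^\eps E\,\Theta_p(\alpha).$$
\end{lemma}

\begin{proof}
For $u\in L^1(\dbT)$, form $\Pi_\varpi u$ by subtracting the mean of $u$, convolving with a de la Vall\'ee Poussin kernel of degree $O(X)$ that reproduces the frequencies up to $4X$, and averaging over the translates by $l/\varpi$. The map $u\mapsto(\Pi_\varpi u)_{\varpi\sim E}$ is bounded from $L^\infty$ to $\ell^\infty(L^\infty)$. By the divisor bound, it has norm $O(X^\eps)$ from $L^2$ to $\ell^2(L^2)$. The Riesz--Thorin theorem therefore gives $\sum_\varpi\|\Pi_\varpi u\|_4^4\ll X^\eps\|u\|_4^4$. Now take $u=S_p(\alpha,\cdot)$, for which $\Pi_\varpi u=S_{p\varpi}(\alpha,\cdot)$.
\end{proof}

\section{An estimate for large values}
In this section we suppose that $X^{1/10}\le D\le X^{1/4}$, and put $Y=X/D$. When $0<G\le D$ and $p\sim D$, let $\grM_p(G)$ be the set of $\alpha\in\dbT$ for which
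$$\|qp^2\alpha\|\le GY^{-2}\quad\text{for some integer $q$ with }1\le q\le XG,$$
and let $\grm_p(G)$ be its complement. Then
\begin{equation}\label{3.1}
\mes\grM_p(G)\ll G^2D^2/X .
\end{equation}
We combine the shifting argument of \cite{W15} with an average over dilations, as in the methods of Vinogradov and Burgess.

\begin{lemma}\label{l3.1}
For $p\sim D$ one can write $S_p=T_p+T_p^\dagger$, with both terms real, so that
$$\oint(T_p^\dagger)^4\ll X^{5+\eps}D^{-6}$$
and
$$\dbE_{p\sim D}\int_{\grm_p(G)}\int_0^1T_p^6\d\beta\d\alpha\ll X^{7+\eps}D^{-4}G^{-1}\qquad(0<G\le D).$$
\end{lemma}

\begin{proof}
Put
$$u_\xi(\alpha,\beta)=|f_{p,\xi}(\alpha,\beta)|^2-\dbE_{l\ ({\rm mod}\ p)}|f_{p,\xi}(\alpha,\beta+l/p^2)|^2,$$
so that $\sum_\xi u_\xi=S_p-S_{p^2}$. We take $T_p=\sum_{\xi\not\equiv0}u_\xi$ and $T_p^\dagger=S_{p^2}+u_0$. By (\ref{1.1}) and the underlying Diophantine equations, one has $\oint u_0^4\ll\oint|f_{p,0}|^8\ll Y^{9/2+\eps}$. The first estimate now follows from Lemma \ref{l2.2}.

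For fixed $(\alpha,\beta)$, the quantity $|f_{p,\xi}(\alpha+k/p^2,\beta+l/p^2)|^2$ depends only on $l+3\xi^2k$ modulo $p$. Consider the linear map that sends a family $(v_\xi)$ of functions on $\dbF_p$ to the function $\sum_{\xi\ne0}(v_\xi-\dbE v_\xi)(l+3\xi^2k)$ on $\dbF_p^2$. Two summands are orthogonal unless their indices agree up to sign. With respect to probability measures, the map thus has norm $O(1)$ from $\ell^2(L^2)$ to $L^2$, and norm $O(p)$ from $\ell^\infty(L^\infty)$ to $L^\infty$. Since $\grm_p(G)$ has period $1/p^2$, interpolation gives
\begin{equation}\label{3.2}
\int_{\grm_p(G)}\int_0^1T_p^6\d\beta\d\alpha\ll D^4\sum_{\xi\not\equiv0}\int_{\grm_p(G)}\int_0^1|f_{p,\xi}|^{12}\d\beta\d\alpha .
\end{equation}

Next define
$$\Phi(\theta_2,\theta_3)=\int_0^1\max_I\Bigl|\sum_{z\in I}e(\theta_1z+\theta_2z^2+\theta_3z^3)\Bigr|^{12}\d\theta_1,$$
where $I$ runs over the subintervals of $[-3Y,3Y]$. The twelfth moment over $\dbT^3$ of the sum over the whole interval is $O(Y^{6+\eps})$, by \cite[Theorem 1.1]{W16}. Completion of the sum therefore gives $\oint\Phi\ll Y^{6+\eps}$. By partial summation, $\Phi$ changes by at most a bounded factor when each $\theta_j$ changes by at most $Y^{-j}$. Also, when $1\le y\le X$, the substitution $x=y+pz$ and partial summation show that
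$$\int_0^1|f_{p,y}(\alpha,\beta)|^{12}\d\beta\ll\Phi(3y\gamma,p\gamma),\qquad\text{where }\gamma=p^2\alpha .$$
Let $\grn$ be the set of $\gamma\in\dbT$ with $\|q\gamma\|>GY^{-2}$ for $1\le q\le XG$. On averaging over $y$ and $p$, we see that the mean of (\ref{3.2}) over $p\sim D$ is
\begin{equation}\label{3.3}
\ll X^\eps D^3Y^{-1}\sum_{p\sim D}\sum_{\substack{1\le y\le X\\ p\nmid y}}\int_\grn\Phi(3y\gamma,p\gamma)\d\gamma\ll X^{2\eps}D^3Y^{10}\sup_{\theta_2,\theta_3}\sum_{p,y}\mes\Gamma_{p,y},
\end{equation}
where $\Gamma_{p,y}$ is the set of $\gamma\in\grn$ with $\|3y\gamma-\theta_2\|\le Y^{-2}$ and $\|p\gamma-\theta_3\|\le Y^{-3}$.

Two points of $\Gamma_{p,y}$ differ by $k/p+O(D^{-1}Y^{-3})$, for some integer $k$ with $\|3yk/p\|\ll Y^{-2}$. This forces $p\mid k$, whence $\mes\Gamma_{p,y}\ll D^{-1}Y^{-3}$. Now fix $\gamma_0\in\Gamma_{p_0,y_0}$. If $\Gamma_{p,y}$ is non-empty, then $m=3(yp_0-py_0)$ satisfies
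$$m\ll XD\quad\text{and}\quad\|m\gamma_0\|\ll DY^{-2}.$$
The integer $m$ determines $p$ modulo $p_0$, and hence determines $p$ and $y$. The displayed inequalities place $m$, paired with the integer nearest to $m\gamma_0$, in a symmetric convex body of area $O(D^4/X)=O(1)$. Since $\gamma_0\in\grn$, the first minimum of this body is $\gg G/D$. Thus only $O(D/G)$ of the sets $\Gamma_{p,y}$ are non-empty. The expression (\ref{3.3}) is therefore $O(X^{2\eps}D^3Y^7/G)$, as required.
\end{proof}

\begin{lemma}\label{l3.2}
Suppose that $\mes\grB_p\le\delta$ for each $p\sim D$. Then
$$\dbE_{p\sim D}\int_{\grB_p}\Theta_p(\alpha)\d\alpha\ll X^\eps\bigl((\delta X)^{1/2}D^{-1}+D+XD^{-4}\bigr).$$
\end{lemma}

\begin{proof}
By Lemmas \ref{l2.2} and \ref{l3.1}, the points with $\alpha\in\grN_p$ or $|S_p|\le2|T_p^\dagger|$ contribute $O(X^{1+\eps}D^{-4})$. At the remaining points one has $S_p^4\le8|S_p||T_p|^3$. Suppose that $\grA_p\subseteq\grm_p(G)$ and $\mes\grA_p\le\kappa$ for each $p$. By Schwarz's inequality and the same lemmas, the remaining points with $\alpha\in\grA_p$ contribute
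$$\ll D^2X^{-4}(\kappa X^2/D)^{1/2}(X^{7+\eps}D^{-4}G^{-1})^{1/2}\ll X^\eps\bigl(\kappa X/(DG)\bigr)^{1/2}.$$
For $\grA_p=\grB_p\setminus\grM_p(D)$ this gives the first term. For $\grA_p=\grM_p(2G)\setminus\grM_p(G)$ it gives $O(X^\eps(DG)^{1/2})$, by (\ref{3.1}). We sum over $G=2^{-j}D$ with $j\ge1$, noting that $\grM_p(G)$ is empty when $G<1/X$.
\end{proof}

Let $\grX(G)$ be the set of $\alpha$ that lie in $\grM_p(G)$ for at least half of the primes $p\sim D$. This set obeys a much stronger bound than (\ref{3.1}).

\begin{lemma}\label{l3.3}
When $0<G\le D$, one has $\mes\grX(G)\ll G^2/X+X^\eps(G^2D^2/X)^6$.
\end{lemma}

\begin{proof}
Put $N=4XGD^2$, $\eta=GY^{-2}$ and $B=N\eta=4G^2D^4/X$. Given $\alpha$, equip $\dbZ^2$ with the norm $\max\{|n|/N,|n\alpha-a|/\eta\}$ of the point $(n,a)$. The successive minima satisfy $\mu_1\mu_2\asymp1/B$. The set of $\alpha$ with $\mu_1\le D^{-2}$ has measure $O(G^2/X)$, and we discard it.

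If $\alpha\in\grM_p(G)$, there is a vector $\mathbf v_p=(qp^2,a)$ of norm at most $1$, with $q\ge1$ and $(q,a)=1$. Its coordinates cannot have highest common factor $p^2$, since $\mu_1>D^{-2}$. If they have highest common factor $p$, then $\mathbf v_p/p$ is one of the $O(1+B/D^2)=O(1)$ primitive vectors of norm at most $1/D$. As $p$ divides its first coordinate, this happens for only $O(1)$ primes. Thus, when $\alpha\in\grX(G)$, the vector $\mathbf v_p$ is primitive for at least a third of the primes $p\sim D$. Each vector serves only $O(1)$ primes, so it follows that $\mu_2\le1$.

Take a basis $(u_1,a_1),(u_2,a_2)$ of $\dbZ^2$ attaining the minima. At the cost of a factor $O(\log X)$, we may suppose that $\mu_j\asymp M_j$ for fixed numbers $M_1$ and $M_2$. Then $u_1$ and $u_2$ are coprime, and $u_j\ll M_jN$. The relation
$$1=|u_1(u_2\alpha-a_2)-u_2(u_1\alpha-a_1)|$$
shows that $|u_1|\gg1/(M_2\eta)$ or $|u_2|\gg1/(M_1\eta)$. The pair $(u_1,u_2)$ determines $(a_1,a_2)$ up to sign and the addition of multiples of $(u_1,u_2)$. It therefore confines $\alpha$ to a subset of $\dbT$ of measure $O(M_1M_2\eta^2)=O(X^{-3})$.

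It remains to count the pairs $(u_1,u_2)$. A primitive vector $\mathbf v_p$ has coprime coordinates $(m_1,m_2)$ in our basis, with $m_j\ll1/M_j$. There are $O(B)$ possibilities for these, and $p^2\mid m_1u_1+m_2u_2$. Six distinct primes, together with their coordinates, thus confine $(u_1,u_2)$ to a lattice of determinant at least $D^{12}$. The number of coprime pairs available in this lattice is
$$\ll1+M_1M_2N^2D^{-12}\ll X^3D^{-12}.$$
Each pair that occurs does so for a positive proportion of all sextuples of primes. Hence there are $O(B^6X^3D^{-12})$ pairs in all, and the lemma follows.
\end{proof}

\begin{theorem}\label{t3.4}
When $V\ge X^{23/35}$, one has $V^8\calE(V)\ll X^{4+\eps}(X/V)^{5/12}$.
\end{theorem}

\begin{proof}
We may suppose that $V\le5X$. Lemma \ref{l2.2} shows that $V^8\calE(V;\grN_1)\ll X^{4+\eps}$, and that for $\alpha\notin\grN_1$ one has $f\ll X^{3/4}$ and $\int_0^1|f|^4\d\beta\ll X^2$. On writing $L=X^3/V^4$, we may therefore suppose that $1\ll L\le X^{13/35}$. Take $D=X^{8/35}$ and $G=L^{8/13}\le D$. By Lemmas \ref{l2.1} and \ref{l3.1},
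\begin{align*}
V^8\calE(V;\dbT\setminus\grX(G))&\le2V^8\,\dbE_{p\sim D}\,\calE(V;\grm_p(G))\\
&\ll V^4\,\dbE_{p\sim D}\Bigl(\frac{D^4}{V^8}\int_{\grm_p(G)}\int_0^1T_p^6\d\beta\d\alpha+\frac{D^2}{V^4}\oint(T_p^\dagger)^4\Bigr)\\
&\ll X^{4+\eps}(L^{5/13}+X^{3/35}).
\end{align*}
Meanwhile, Lemma \ref{l3.3} gives
$$V^8\calE(V;\grX(G)\setminus\grN_1)\ll V^4X^2\mes\grX(G)\ll X^{4+\eps}(L^{3/13}+L^{83/13}X^{-79/35}),$$
and this is $O(X^{4+\eps}L^{4/13})$. In our range, both $L^{5/13}$ and $X^{3/35}$ are $O((XL)^{5/48})$. Since $XL=(X/V)^4$, the proof is complete.
\end{proof}

\section{A complete exponential sum}
When $q$ is squarefree and coprime to $6$, and $\bfc\in\dbZ^8$, define the real numbers
$$K_q(a,b)=q^{-1/2}\sum_{x=1}^qe((ax^3+bx)/q),\qquad\lambda_q(\bfc)=\dbE_{a,b}\prod_{i=1}^8K_q(a,b+c_i).$$
Here and below, $a$ runs over the reduced residues and $b$ over all residues modulo $q$. When $(t,q)=1$ one has $K_q(at^3,bt)=K_q(a,b)$, and so $\lambda_q(t\bfc)=\lambda_q(\bfc)$. By the Chinese remainder theorem, it follows that $\lambda_q(\bfc)$ is multiplicative in $q$. Weil's bound $|K_p(a,b)|\le2$ gives $\lambda_p(\bfc)\ll1$.

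We call a vector $\bfc$ with coordinates in a field \emph{paired} if its coordinates can be arranged in four equal pairs. We call it \emph{special} if it is paired, or if after a permutation one has $c_1=c_2=c_3$ and there are $x_4,\dots,x_8$ in the algebraic closure with
\begin{equation}\label{4.1}
x_j^2=c_j-c_1\quad(4\le j\le8),\qquad\sum_{j=4}^8x_j=\sum_{j=4}^8x_j^3=0 .
\end{equation}
Finite morphisms are closed, so the special vectors are the common zeros of a fixed finite set of polynomials with integer coefficients. Consequently, if $\bfc\in\dbZ^8$ is not special and $|\bfc|\le C$, with $C\ge 2$, then $\bfc$ is special modulo $p$ for only $O(\log C)$ primes $p$.

\begin{lemma}\label{l4.1}
If $\bfc$ is not special modulo $p$, then $\lambda_p(\bfc)\ll1/p$.
\end{lemma}

\begin{proof}
We may suppose that $p$ is large. Let $N$ count the solutions of $\sum x_i=\sum x_i^3=0$ in $\dbF_p^8$, and let $N_\bfc$ count those that also satisfy $\bfc\cdot\bfx=0$. By averaging $\lambda_p(t\bfc)$ over $t\ne0$, we find that
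$$\lambda_p(\bfc)=p^{-3}(p-1)^{-2}(pN_\bfc-N).$$
Weil's bound gives $N=p^6+O(p^4)$. It therefore suffices to show that the projective variety
$$\calV_\bfc:\quad\sum x_i=\sum c_ix_i=\sum x_i^3=0$$
has $p^4+p^3+O(p^2)$ points over $\dbF_p$.

Suppose first that $\bfc\in\mathbb C^8$ is not special. A singular point $\bfx$ of $\calV_\bfc$ satisfies $x_i^2=\rho c_i+\sigma$ $(1\le i\le8)$ for some $\rho$ and $\sigma$. There are finitely many such points with $\rho=0$, and otherwise we may scale so that $\rho=1$. If infinitely many $\sigma$ occurred, then one of the algebraic functions $\sum\pm\sqrt{c_i+\sigma}$ would vanish identically. Square roots of distinct monic linear polynomials are linearly independent, so $\bfc$ would be paired. Thus $\calV_\bfc$ is a cubic fourfold in $\mathbb P^5$ with isolated singularities.

At a singular point $\bfx$, the Hessian is proportional to the form $\sum x_iy_i^2$ on $\mathcal L/\langle\bfx\rangle$, where $\mathcal L$ is defined by $\sum y_i=\sum c_iy_i=0$. The radical of this form on $\mathcal L$ consists of those $\mathbf y$ for which the vector $(x_iy_i)$ lies in the span of $(1,\dots,1)$ and $\bfc$. If no $x_i$ vanishes, the radical plainly has dimension at most $2$. If one or two vanish, then the map $\mathbf y\mapsto(x_iy_i)$ on the radical has image and kernel each of dimension at most $1$, and the same conclusion holds. Three cannot vanish, since $\bfc$ is not special. The Hessian therefore has corank at most $1$. By the splitting lemma, the singularity is analytically equivalent to $y_1^2+\dots+y_4^2+t^m=0$ for some $m\ge2$.

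The monodromy eigenvalues of this singularity are the $m$-th roots of unity other than $1$, so its link is a rational homology sphere \cite[\S\S8 and 9]{Milnor}. Hence $\calV_\bfc$ is a rational homology manifold, and satisfies Poincar\'e duality over $\mathbb Q$. By the Lefschetz hyperplane theorem, its Betti numbers in degrees below $4$ are those of $\mathbb P^5$. Thus
\begin{equation}\label{4.2}
b_6=b_8=1,\quad\text{and}\quad b_i=0\text{ for all other }i>4 .
\end{equation}

Now regard the $\calV_\bfc$ as a proper family over affine $8$-space over $\dbZ[\frac12]$. The $2$-adic Betti numbers of the fibres are constructible functions on the base \cite[Chapter VI]{Milne}, and in particular are bounded. The non-special points at which (\ref{4.2}) fails form a constructible set. By the comparison theorem this set has no point of characteristic zero, so it lies over finitely many primes. Hence (\ref{4.2}) holds for our fibre when $p$ is large. Its cohomology in degrees $8$ and $6$ is then spanned by powers of the hyperplane class, and contributes $p^4+p^3$ to the trace formula. By Deligne \cite[Th\'eor\`eme 3.3.1]{Del}, the eigenvalues of Frobenius in degree $i$ have modulus at most $p^{i/2}$. The remaining degrees therefore contribute $O(p^2)$.
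\end{proof}

Let $\calC_d$ be the set of $\bfc\in\dbZ^8$ with $c_{2i-1}\equiv c_{2i}\pmod d$ and $c_{2i-1}\ne c_{2i}$ for $1\le i\le4$.

\begin{lemma}\label{l4.2}
Suppose that $C\ge d^2$ and $p>3$. There are $O(C^8/d^4)$ vectors $\bfc\in\calC_d$ with $|\bfc|\le C$. Of these, $O(C^4/d^2)$ are special, and $O(C^4+C^8/p^4)$ are special modulo $p$.
\end{lemma}

\begin{proof}
The first assertion is clear. If $\bfc\in\calC_d$ is paired, then none of its pairs is $\{2i-1,2i\}$. Each of the four values is therefore congruent to another modulo $d$, and there are $O(C^2(C/d)^2)$ such vectors. If $\bfc$ satisfies (\ref{4.1}), group the non-zero $x_j$ according to the class of $c_j-c_1$ modulo rational squares. By the linear independence of square roots, both sums in (\ref{4.1}) vanish on each group. A group cannot have one or three members, and a group of two or four members splits into pairs $\pm x$. So either $\bfc$ is paired, or $c_j-c_1=tu_j^2$ $(4\le j\le8)$ with integers $t\ne0$ and $u_j$ satisfying $\sum u_j=0$. The latter case yields $O(C\sum_{t\ge1}(C/t)^2)=O(C^3)$ vectors, which suffices.

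Modulo $p$, a paired vector is determined by four of its coordinates. In (\ref{4.1}), the coordinates $c_1,c_4,c_5,c_6$ determine $x_4,x_5,x_6$ up to sign. These in turn leave $O(1)$ choices for $x_7$ and $x_8$, unless $x_4+x_5+x_6=0$. In that case $x_4x_5x_6=0$ and $\bfc$ is paired. Thus there are $O(C^4(1+C/p)^4)$ vectors in all.
\end{proof}

\section{Fractions with factorable denominators}
From now on we take $\psi=\phi$, unless we say otherwise. Suppose that $R\ge3$, $P\ge2R$ and $Q=P^2R\le X^2$. Let $\nu=\nu_{Q,R}$ be the distribution of $a/q$, where $q=p_1p_2r$, the primes $p_1\sim P$, $p_2\sim2P$ and $r\sim R$ are chosen uniformly and independently, and $a$ is then a uniformly chosen reduced residue modulo $q$. Put
$$A_d(X;Q,R)=X^3\int_{|z|\le X^{-3}}\int_\dbT\Theta_d(\gamma+z)\d\nu(\gamma)\d z .$$
The following lemma is a form of Jutila's circle method \cite{Jut}.

\begin{lemma}\label{l5.1}
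When $d\le X$, there is a set $\grB_d\subseteq\dbT$ with
$$\mes\grB_d\ll\frac{X^{3+\eps}}{dQ^2}\quad\text{and}\quad\int_{\dbT\setminus\grB_d}\Theta_d(\alpha)\d\alpha\le A_d(X;Q,R).$$
\end{lemma}

\begin{proof}
The evaluation of Ramanujan's sum gives $\widehat\nu(n)\ll Q^{-1}(\log2|n|)^3$ for $n\ne0$. Let $\rho$ be the density of the convolution of $\nu$ with the uniform probability measures on $\{k/d:1\le k\le d\}$ and on $[-X^{-3},X^{-3}]$. Then
$$\int_0^1(\rho-1)^2\d\alpha\le\sum_{m\ne0}|\widehat\nu(dm)|^2\min\{1,X^6(dm)^{-2}\}\ll X^{3+\eps}/(dQ^2).$$
Take $\grB_d$ to be the set where $\rho<\frac12$. Since $\Theta_d$ has period $1/d$, one has $2\int_0^1\rho\,\Theta_d\d\alpha=A_d(X;Q,R)$, and the lemma follows.
\end{proof}

We next record a summation formula that will be used in both directions. Let $w$ lie in a fixed bounded subset of the Schwartz space, and put $\widehat w(\xi)=\int w(t)e(-t\xi)\d t$. Define
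$$S(a,b)=\sum_{\substack{x\equiv y\ ({\rm mod}\ d)\\x\ne y}}w(x/N)\overline{w(y/N)}\,e\Bigl(\frac{a(x^3-y^3)+b(x-y)}q\Bigr).$$

\begin{lemma}\label{l5.2}
Suppose that $N\ge1$, that $q$ is squarefree with $(q,6d)=1$, and that $q\ge N^{4/3}$. Then there is a real function $S^*(a,b)$ with
\begin{equation}\label{5.1}
\dbE_{a,b}(S-S^*)^4\ll1+N^7d^{-3}q^{\eps-2}
\end{equation}
and
\begin{equation}\label{5.2}
\dbE_{a,b}(S^*)^4=\frac{N^8}{(dq)^4}\sum_{\bfc\in\calC_d}\lambda_q(\bfc)\prod_{i=1}^4\widehat w\Bigl(\frac{c_{2i-1}N}{dq}\Bigr)\overline{\widehat w\Bigl(\frac{c_{2i}N}{dq}\Bigr)} .
\end{equation}
\end{lemma}

\begin{proof}
Write $w_c=\widehat w(cN/(dq))$, and let $\bar d$ and $\bar q$ be the inverses of $d$ modulo $q$ and of $q$ modulo $d$. Poisson summation gives
$$\sum_{x\equiv\xi\ ({\rm mod}\ d)}w(x/N)e\Bigl(\frac{ax^3+bx}q\Bigr)=\frac N{d\sqrt q}\sum_cw_c\,e(c\bar q\xi/d)K_q(a,b+\bar dc).$$
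On summing the squared modulus over $\xi$, we obtain
$$S(a,b)+\sum_x|w(x/N)|^2=\frac{N^2}{dq}\sum_{c\equiv c'\ ({\rm mod}\ d)}w_c\overline{w_{c'}}K_q(a,b+\bar dc)K_q(a,b+\bar dc').$$
Let $S^*$ be the part of the right hand side with $c\ne c'$. Then (\ref{5.2}) holds, because $\lambda_q(\bar d\bfc)=\lambda_q(\bfc)$.

For the part with $c=c'$, we write
$$K_q(a,b)^2=\sum_{n=1}^q\Gamma(n)e(bn/q),\qquad\Gamma(n)=\frac1q\sum_{x=1}^qe\bigl(a((x+n)^3-x^3)/q\bigr),$$
and note that $|\Gamma(n)|=((n,q)/q)^{1/2}$. By Poisson summation in $c$, this part equals
$$N\sum_{d\mid n}\Gamma(n)e(bn/q)\int w(t+n/N)\overline{w(t)}\d t .$$
The term $n=0$ is $\sum_x|w(x/N)|^2+O(1)$, and the terms with $|n|\ge q/2$ contribute $O(1)$. The remaining coefficients of $e(bn/q)$ have $\ell^1$-norm $O(N^2d^{-1}q^{\eps-1/2})$ and squared $\ell^2$-norm $O(N^3d^{-1}q^{\eps-1})$. Parseval's identity in $b$ now gives (\ref{5.1}).
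\end{proof}

\begin{theorem}\label{t5.3}
Suppose, in addition to the conditions above on $P$, $Q$ and $R$, that
$$R\le X^{1/2},\qquad P\ge d^2,\qquad Q\ge dX,\qquad dQ^2\ge X^3,$$
and that no prime $r\sim R$ divides $d$. Then
$$A_d(X;Q,R)\ll X^\eps\bigl(1+R^{-1}W_d(X/R)+d^2R^{1/2}Q^{5/2}X^{-4}\bigr).$$
\end{theorem}

\begin{proof}
The hypotheses imply that $Q\ge X^{4/3}$ and $d\le X^{1/2}$. Fix a small $\eps>0$, put $C=X^\eps dQ/X$, and write $\lesssim$ for an inequality valid up to a factor $O(X^{O(\eps)})$. Note that $C\ge d^2$.

Fix $z$ with $|z|\le X^{-3}$. Since $q>16X$, the integral defining $\Theta_d(a/q+z)$ equals the mean of its integrand over the points $\beta=b/q$. We apply Lemma \ref{l5.2} with $N=X$ and $w(t)=\phi(t)e(zX^3t^3)$. After multiplication by $d^2X^{-4}$, the error (\ref{5.1}) is $\lesssim1$, because $dQ^2\ge X^3$. The terms of (\ref{5.2}) with $|\bfc|>C$ are negligible. For $q\asymp Q$, the coefficient of $\lambda_q(\bfc)$ in (\ref{5.2}) and its first two derivatives with respect to $\log q$ are $O(X^8(dQ)^{-4})$, uniformly in $\bfc$. By Fourier inversion in $\log q$, this coefficient is thus equal to $X^8(dQ)^{-4}\int\kappa(\bfc,t)q^{it}\d t$, with $\kappa(\bfc,t)\ll(1+t^2)^{-1}$. Put
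$$\Lambda_M(\bfc,t)=\dbE_{p\sim M}\,p^{it}\lambda_p(\bfc).$$
Then multiplicativity gives
$$A_d(X;Q,R)\lesssim1+\frac{d^2}{C^4}\sup_t\sum_{\substack{\bfc\in\calC_d\\|\bfc|\le C}}|\Lambda_P(\bfc,t)\Lambda_{2P}(\bfc,t)\Lambda_R(\bfc,t)| .$$
By Lemma \ref{l4.2}, the special vectors contribute $O(1)$. Any other vector is special modulo only $O(\log X)$ primes, so Lemma \ref{l4.1} gives $|\Lambda_R(\bfc,t)|\lesssim1/R$. On writing $\omega(\bfc)=\prod_{i=1}^8\phi(c_i/C)$, we deduce that
\begin{equation}\label{5.3}
A_d(X;Q,R)\lesssim1+R^{-1}\max_{M\in\{P,2P\}}\sup_t\frac{d^2}{C^4}\sum_{\bfc\in\calC_d}\omega(\bfc)|\Lambda_M(\bfc,t)|^2 .
\end{equation}

Expand the square as a mean over $p,p'\sim M$. By Lemmas \ref{l4.1} and \ref{l4.2}, and since $P\ge d^2$, the terms with $p=p'$ contribute to the expression under the supremum an amount
\begin{equation}\label{5.4}
\lesssim\frac{d^2}{C^4P}\Bigl(\frac{C^8}{d^4P^2}+C^4+\frac{C^8}{P^4}\Bigr)\ll1+\frac{C^4}{d^2P^3}.
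\end{equation}

When $p\ne p'$, we apply Lemma \ref{l5.2} again, now with $q=pp'$, $N=dpp'/C$ and $\widehat w=\phi$. Here $N\asymp N_0$, where $N_0=X^{1-\eps}/R$. Since $N^3\ll dP^4$, we obtain
\begin{equation}\label{5.5}
0\le\frac{d^2}{C^4}\sum_{\bfc\in\calC_d}\omega(\bfc)\lambda_{pp'}(\bfc)=\frac{d^2}{N^4}\dbE_{a,b}(S^*)^4\lesssim1+\frac{d^2}{N_0^4}\dbE_{a,b}S^4 .
\end{equation}
Up to a negligible error, one has $S(a,b)=F_N(a/q,b/q)$, where
$$F_N(\alpha,\beta)=\sum_{\substack{|x|,|y|\le X/R\\x\equiv y\ ({\rm mod}\ d),\ x\ne y}}w(x/N)w(y/N)e(\alpha(x^3-y^3)+\beta(x-y)).$$

Let $F$ be any sum over these same pairs $(x,y)$, with bounded coefficients independent of $p$ and $p'$. For each $\beta$, the function $F^2$ is a trigonometric polynomial in $d\alpha$ of degree $O((X/R)^3/d)$, which is $O(P^4)$. The distinct points $da/(pp')$ are spaced $\gg P^{-4}$ apart modulo $1$. Hence the large sieve inequality \cite[Theorem 7.7]{IK} gives
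$$\dbE_{p\ne p'}\dbE_{a,b}\Bigl|F\Bigl(\frac a{pp'},\frac b{pp'}\Bigr)\Bigr|^4=\dbE_{p\ne p'}\dbE_a\int_0^1\Bigl|F\Bigl(\frac a{pp'},\beta\Bigr)\Bigr|^4\d\beta\lesssim\oint|F|^4 .$$
By orthogonality, and since $\phi\ge0$ with $\phi=1$ on $[-1,1]$, the last integral is $O(d^{-2}(X/R)^4W_d(X/R))$. This estimate applies to $F_{N_0}$, and to $u\,\partial F_u/\partial u$ for each $u\asymp N_0$. As $F_N=F_{N_0}+\int_{N_0}^N(\partial F_u/\partial u)\d u$, Minkowski's inequality shows that it applies also to $F_N$, although $N$ depends on $pp'$. The mean of (\ref{5.5}) over $p\ne p'$ is therefore $\lesssim1+W_d(X/R)$.

We insert this bound and (\ref{5.4}) into (\ref{5.3}). Since $C^4/(d^2P^3R)\lesssim d^2R^{1/2}Q^{5/2}X^{-4}$, the theorem follows.
\end{proof}

\section{The eighth moment}
In this section we write $Z=X^{1/35}$. We begin by estimating the mean value to which Theorem \ref{t5.3} will lead us.

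\begin{lemma}\label{l6.1}
Suppose that $X_1\asymp Z^{29}$. When $Z^5\le D\le10Z^6$, one has $\dbE_{p\sim D}W_p(X_1)\ll Z^{10}$. When $D=Z^6$, one has $\dbE_{p\sim D}W_p(X_1)\ll Z^{6+\eps}$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{l3.2} with $\delta=1$. For the second, we apply Lemma \ref{l5.1} and Theorem \ref{t5.3} with $X_1$ in place of $X$, and with $d=p$, $Q=Z^{43}$ and $R=Z^2$. Here $P=Z^{41/2}$, and all the hypotheses hold. The sets $\grB_p$ have measure $O(Z^{\eps-5})$, so by Lemma \ref{l3.2} they contribute
$$\ll Z^\eps\bigl((Z^{-5}Z^{29})^{1/2}Z^{-6}+Z^6+Z^5\bigr)\ll Z^{6+\eps}.$$
The same lemma, with $\delta=1$ and with $X_1/R\asymp Z^{27}$ in place of $X$, gives $\dbE_pW_p(X_1/R)\ll Z^{15/2+\eps}$. Hence
$$\dbE_{p\sim D}A_p(X_1;Q,R)\ll Z^\eps(1+Z^{11/2}+Z^{9/2}),$$
and the second bound follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1.1}]
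By orthogonality, one has $I_8(X)\le\oint|f|^8$. It follows from (\ref{1.1}) that $\oint|f|^6\ll X^{3+\eps}$, so the points with $|f|^2\le20XZ^5$ contribute $O(X^{4+\eps}Z^5)$. By a dyadic dissection, the first estimate of the theorem will follow once we show that
\begin{equation}\label{6.1}
V^8\calE(V)\ll X^{4+\eps}Z^5\qquad(V^2\ge20XZ^5).
\end{equation}
When $V^2\ge XZ^{11}$, that is $V\ge X^{23/35}$, this is a consequence of Theorem \ref{t3.4}. For the remaining $V$ we average over moduli $d$ chosen as follows.
\begin{enumerate}
\item[(i)] If $V^2\le200XZ^6$, put $D=V^2/(20X)$, and take $d=p$ with $p\sim D$.
\item[(ii)] If $200XZ^6<V^2<XZ^{11}$, put $D=Z^6$ and $E=V^2/(40DX)$, and take $d=p\varpi$ with $p\sim D$ and $\varpi\sim E$. Here $5<E<Z^5$.
\end{enumerate}
In both cases one has $10dX\le V^2\ll dX$. Put $Q=Z^{50}$ and $R=20Z^6$, and let $\grB_d$ be the set supplied by Lemma \ref{l5.1}. We apply Lemma \ref{l2.1} with $\grA=\dbT$. For $\alpha\in\grB_d\setminus\grN_d$ we use the mean square estimate of Lemma \ref{l2.2}, and elsewhere we use the bound $S_d^2\le(2d/V^2)^2S_d^4$. This gives
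\begin{align}
V^8\calE(V)&\ll X^4A_d(X;Q,R)+X^{4+\eps}+V^4X^2d^{-1}\mes\grB_d\notag\\
&\ll X^4A_d(X;Q,R)+X^{4+\eps}Z^5,\label{6.2}
\end{align}
since $X^3/Q^2=Z^5$.

We have $P\asymp Z^{22}$ and $Z^5<p\le R$. Thus Theorem \ref{t5.3} applies to each $p\sim D$, and $p^2R^{1/2}Q^{5/2}X^{-4}\ll1$. Consequently,
$$\dbE_{p\sim D}A_p(X;Q,R)\ll X^\eps\bigl(1+Z^{-6}\,\dbE_{p\sim D}W_p(X/R)\bigr).$$
By Lemma \ref{l6.1}, this is $O(Z^5)$ in case (i), and $O(X^\eps)$ in case (ii). In the latter case, Lemma \ref{l2.3} gives
$$\dbE_{p\sim D}\dbE_{\varpi\sim E}A_{p\varpi}(X;Q,R)\ll X^\eps E\,\dbE_{p\sim D}A_p(X;Q,R)\ll X^{2\eps}Z^5 .$$
On averaging (\ref{6.2}) over $d$, we obtain (\ref{6.1}) in both cases. Hence
\begin{equation}\label{6.3}
I_8(X)\le\oint|f|^8\ll X^{29/7+\eps}.
\end{equation}

For the second estimate, take $\psi$ to be the characteristic function of $(0,1]$, so that $f=g$. The bound $V^8\calE(V)\ll X^{4+\eps}(X/V)^{5/12}$ holds for $V\ge X^{23/35}$ by Theorem \ref{t3.4}. It holds for $V<X^{23/35}$ by the bound for $I_8(X)$ just proved, since then $(X/V)^{5/12}>X^{1/7}$. Thus $V^s\calE(V)\ll X^{s-4+\eps}$ whenever $s\ge101/12$ and $1\le V\le X$. A dyadic summation completes the proof.
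\end{proof}

\begin{proof}[The proof of Theorem \ref{t1.2}]
Take $d=1$, $Q=X^{63/40}$ and $R=X^{1/8}$. From (\ref{6.3}) we have $W_1(X/R)\ll(X/R)^{1/7+\eps}\ll RX^\eps$. Also $R^{1/2}Q^{5/2}=X^4$. Theorem \ref{t5.3} therefore gives $A_1(X;Q,R)\ll X^\eps$. The set $\grB_1$ of Lemma \ref{l5.1} has measure $O(X^{-3/20+\eps})$. Since $|f|^8\ll X^4+S_1^4$, the theorem follows with $\grB=\grB_1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Del} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.
\bibitem{HB95} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.
\bibitem{HB98} D. R. Heath-Brown, \emph{The circle method and diagonal cubic forms}, Philos. Trans. Roy. Soc. London Ser. A \textbf{356} (1998), 673--699.
\bibitem{Hoo} C. Hooley, \emph{On Waring's problem}, Acta Math. \textbf{157} (1986), 49--97.
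\bibitem{Hua} L.-K. Hua, \emph{The additive prime number theory}, Trav. Inst. Math. Stekloff \textbf{22} (1947).
\bibitem{HW} K. Hughes and T. D. Wooley, \emph{Discrete restriction for $(x,x^3)$ and related topics}, Int. Math. Res. Not. (2022); arXiv:1911.12262.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{Jut} M. Jutila, \emph{Transformations of exponential sums}, Proceedings of the Amalfi Conference on Analytic Number Theory (Maiori, 1989), Univ. Salerno, 1992, 263--270.
\bibitem{LW} X. Lai and H. Wu, \emph{An improved estimate for discrete $L^8$ restriction on the cubic curve}, arXiv:2611.32210.
\bibitem{Mal} D. Maldague, \emph{Sharp $L^9$ and high-amplitude $L^8$ estimates for two-dimensional cubic Weyl sums with general coefficients}, arXiv:2612.07774.
\bibitem{Milne} J. S. Milne, \emph{\'Etale cohomology}, Princeton Univ. Press, 1980.
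\bibitem{Milnor} J. Milnor, \emph{Singular points of complex hypersurfaces}, Princeton Univ. Press, 1968.
\bibitem{Wang} V. Y. Wang, \emph{Diagonal cubic forms and the large sieve}, arXiv:2108.03395.
\bibitem{W15} T. D. Wooley, \emph{Mean value estimates for odd cubic Weyl sums}, Bull. London Math. Soc. \textbf{47} (2015), 946--957; arXiv:1401.7152.
\bibitem{W16} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. \textbf{294} (2016), 532--561.
\end{thebibliography}
\end{document}
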